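# $T$ Periods Identify Order-$T$ Moments: The Identified Set in Discrete Choice Panel Models with Feedback

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper describes the identified set in discrete choice panel models with an unrestricted distribution of multidimensional individual effects and with regressors that may respond to past outcomes. We cover analytic models with bounded effects, including probit and logit with random slopes and state dependence. Under regularity conditions the answer has the same form in all of them. Up to errors exponentially small in the number of periods $T$, the data determine the moments of the individual effects through order $cT$, and they determine nothing beyond the moments through order $CT$. Sharp bounds on every bounded effect therefore lie between the solutions of two classical moment problems. The identified sets for the distribution and quantiles of individual treatment effects have diameter of exact order $1/T$, while those for smooth averages shrink exponentially. An exponentially small amount of feedback is enough to produce these limits. We also show that the minimax rate for estimating the distribution of individual effects from $n$ individuals is $1/T+1/\sqrt{T\log n}$ when $T$ is at most a small power of $n$.

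## 1 Introduction

Many questions asked of panel data concern the distribution of effects across individuals. One may want the average effect of a child on labor force participation, the median effect, or the share of women for whom the effect is large. With a discrete outcome and unrestricted heterogeneity, a panel of length $T$ generally only bounds these objects. The problem is harder when today's regressor can respond to yesterday's outcome in a way that differs across individuals. Sharp bounds can be written as values of linear programs, but the programs grow exponentially with $T$ and say little about which features of heterogeneity the data reveal.

Chernozhukov, Fernández-Val, Hahn, and Newey (2013, hereafter CFHN) measured the information in a panel by the rate at which the identified set shrinks with $T$. For logit with a binary regressor they obtained an exponential rate for the average effect, because the data reveal $T$ moments of a transformation of the individual effect. They expected similar gains in other models. Their argument uses the algebra of logit and concerns one effect. The general question is what $T$ periods identify about the whole distribution of heterogeneity.

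We answer this question, up to constant multiples of $T$, for analytic discrete choice models with unrestricted feedback. Let $\mathcal F_T$ be the identified set for the distribution of the individual effects. Let $\mathcal M_k$ be the set of distributions that have the true moments through order $k$. Our main result, Theorem 3, is that

$$\mathcal M_{CT}\ \subset\ \mathcal F_T\ \subset\ \mathcal M_{cT},$$

where each inclusion holds up to a total variation distance that is exponentially small in $T$. The link function, the dimension of the effects, and the law of the regressors enter only through the constants. Thus the moment mechanism of logit is present in all of these models, and under feedback nothing else is.

The result reduces identification of an effect to a question in approximation theory. Average effects are analytic in the individual effect, and their identified sets shrink exponentially. The distribution of individual treatment effects is identified at the exact resolution $1/T$, although each individual's own effect can be estimated only at rate $T^{-1/2}$.

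The two inclusions have separate proofs. For the outer one we construct, for any analytic function of the individual effect, a statistic whose bias is exponentially small under every form of feedback. For the inner one we start from a distribution with the right moments and adjust the feedback, period by period, until the law of the data is matched exactly. The adjustment is exponentially small. Any further identifying power of strict exogeneity is therefore lost under exponentially small departures from it.

The same statistics give an estimator of the distribution of individual effects. We show that it attains the minimax rate in Wasserstein distance. Identification is the binding constraint when $T$ is below order $\log n$, and sampling error is binding above it.

The closest work on feedback is by Bonhomme, Dano, and Graham (2023, 2025). The first paper shows that the slope in binary choice with a predetermined binary regressor is typically not identified for any $T$. The second characterizes the moment conditions that are exactly robust to feedback. Chamberlain (2022) and Lee (2026) study linear models with random coefficients, and Lee bounds their distribution function. Honoré and Tamer (2006) and Botosaru, Loh, and Muris (2026) give ways to compute identified sets. Bonhomme (2026) surveys the area. To our knowledge, none of this work determines the size or form of the identified set as a function of $T$.

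Exact reductions to moment problems are known for logit with strictly exogenous regressors; see Davezies, D'Haultfœuille, and Laage (2021) and Dobronyi, Gu, Kim, and Russell (2025). Dhaene and Weidner (2023) and Beyhum, Dhaene, Pakel, and Weidner (2026) reduce bias to high order using the likelihood of the outcomes given the whole regressor path, which is not available under feedback. For binomial mixtures without regressors, our estimation rates are those of Tian, Kong, and Valiant (2017) and Vinayak, Kong, Valiant, and Kakade (2019).

We borrow several devices. Waiting for a regressor value to occur comes from CFHN. Estimating each factor in a Taylor expansion from fresh data is used by Koltchinskii and Li (2023), and sequential bias correction by Deshpande, Mackey, Syrgkanis, and Taddy (2018). Local moment matching is from Han, Jiao, and Weissman (2018). Lower bounds from matched moments go back to Lepski, Nemirovski, and Spokoiny (1999).

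Our results have limits. The constants $c$ and $C$ are not matched, and we do not treat unbounded effects or time effects. If strict exogeneity is imposed exactly, we claim only the outer inclusion.

Section 2 gives the models. Sections 3 and 4 give the outer and inner results. Section 5 combines them and derives rates. Section 6 considers estimation. All proofs are in the Supplemental Material.

## 2 The Models and Effects

We observe $n$ independent and identically distributed individuals and drop the individual subscript. In period $t=1,\dots,T$ there is an outcome $Y_t$ in a finite set $\mathcal Y$ and a regressor $W_t$ in a compact Euclidean set $\mathcal W$. The regressor may be discrete or continuous. Let

$$X_t=(W_t,Y_{t-1})\in\mathcal X=\mathcal W\times\mathcal Y,\qquad Z^t=(W_1,Y_1,\dots,W_t,Y_t).$$

We hold $Y_0$ fixed. When it is random, the results apply given each of its values.

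The individual effect $\alpha$ lies in a compact box $A\subset\mathbb R^p$. A common parameter $\beta$, which may be absent, lies in a compact box $\mathbb B$. Both boxes have nonempty interior. Write $\theta=(\beta,\alpha)\in\Theta=\mathbb B\times A\subset\mathbb R^q$.

Fix $r>0$ and let $U\subset\mathbb C^q$ be the set of points within distance $r$ of $\Theta$ in the maximum norm. We call a function *analytic* if it is continuous on $U$, holomorphic in its interior, and real on $\Theta$. Let $\|\psi\|_U=\sup_U|\psi|$.

**Assumption 1.** *There is a known function $\mathcal L$ with*

$$\Pr(Y_t=y\mid W_t,Z^{t-1},\alpha)=\mathcal L(y\mid X_t,\beta,\alpha),\qquad t=1,\dots,T.$$

*It is continuous on $\mathcal X\times U$, analytic in $\theta$, and strictly positive on $\mathcal X\times\Theta$.*

This is a semiparametric form of the predetermined time homogeneity condition of CFHN. A *structure* consists of $\beta$, a distribution $F$ for $\alpha$ on $A$, and the *feedback*, meaning the conditional laws of $W_t$ given $(Z^{t-1},\alpha)$. The model restricts neither $F$ nor the feedback. In particular, the feedback need not be Markov or stationary.

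**Assumption 2.** *The map $\theta\mapsto(\mathcal L(y\mid x,\theta))_{y\in\mathcal Y,\,x\in\mathcal X}$ is one-to-one on $\Theta$, and so is its derivative at every $\theta\in\Theta$.*

**Assumption 3.** *There are $\kappa\in(0,1]$ and a probability $\nu$ with support $\mathcal W$ such that $\Pr(W_t\in\cdot\mid Z^{t-1})\ge\kappa\nu(\cdot)$ for all $t$.*

Assumption 2 says that $\theta$ could be learned from one infinitely long history. Assumption 3 says that the regressor keeps varying. It involves only observed variables, so it holds for every structure that generates the data if it holds for one.

A leading example is binary choice,

$$\mathcal L(1\mid x,\theta)=H\big(b_1(x)'\beta+b_2(x)'\alpha\big).\tag{1}$$

Here $H$ is a real analytic CDF with positive density, $b_1$ and $b_2$ are continuous, and $b_2$ includes a constant. This covers probit and logit with random slopes and state dependence. For small enough $r$, Assumptions 1 and 2 hold when the vectors $(b_1(x),b_2(x))$ span $\mathbb R^q$. A second example is nonparametric binary choice with finite $\mathcal W$, where $\alpha$ lists the individual's choice probabilities at each $x$ and these are bounded away from zero and one.

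An *individual effect of treatment* is an analytic function $\Delta(\beta,\alpha)$, such as $\mathcal L(y\mid x^a,\theta)-\mathcal L(y\mid x^b,\theta)$. We are interested in its mean, its distribution function, and its quantiles, and in $F$ itself.

Let $(\beta,F)$ be the true values. The identified set $\mathcal I_T$ consists of the pairs $(\beta',F')$ that, with some feedback, generate the true law of $Z^T$. Its projection on $F'$ is $\mathcal F_T$. Define

$$d_k(F,F')=\sup\Big\{\Big|\int P\,d(F-F')\Big|:\ P\text{ a polynomial},\ \deg P\le k,\ \sup_A|P|\le1\Big\},$$

and let $\mathcal M_k$ be the set of distributions $F'$ on $A$ with $d_k(F,F')=0$. The total variation distance is $d_{TV}$. The Wasserstein distance $d_W(F,F')$ is the supremum of $\int\psi\,d(F-F')$ over 1-Lipschitz $\psi$. Throughout, $c$ and $C$ are positive constants that do not depend on $n$ or $T$.

## 3 Approximately Identified Effects

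Exactly unbiased statistics seldom exist under feedback. The first result shows that nearly unbiased ones always do.

**Theorem 1.** *Suppose that Assumptions 1 and 2 are satisfied and $T\ge C$. For every analytic $\psi$ there is a statistic $h_\psi(Z^T)$ such that, under every structure satisfying Assumption 3,*

$$\Big|E[h_\psi]-\int\psi(\beta,\alpha)\,dF(\alpha)\Big|\le Ce^{-cT}\|\psi\|_U,\qquad E[h_\psi^2]\le C\|\psi\|_U^2 .$$

To see the idea, let $\theta$ be scalar. Early periods give a preliminary estimate $\hat\theta$, and we write $\psi(\theta)=\psi(\hat\theta)+(\theta-\hat\theta)Q(\theta)$. A fresh block of periods gives an estimate of $\theta-\hat\theta$. Its error is a martingale difference plus a known function of $\theta$ that is small near $\hat\theta$.

We replace the factor $\theta-\hat\theta$ by this estimate less the known function. The result is a new function of $\theta$ that has the same expectation at the truth and varies less near $\hat\theta$ by a fixed factor. After a number of blocks proportional to $T$, the function is constant up to an exponentially small error. That constant is $h_\psi$.

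Observationally equivalent structures give $h_\psi$ the same mean. Hence every $(\beta',F')\in\mathcal I_T$ satisfies

$$\Big|\int\psi(\beta',\alpha)\,dF'-\int\psi(\beta,\alpha)\,dF\Big|\le Ce^{-cT}\|\psi\|_U.\tag{2}$$

A polynomial of degree $k$ that is bounded by one on $A$ has $\|\psi\|_U\le C^k$. So (2) is informative up to a degree proportional to $T$.

## 4 Limits to Identification

We next show that the data reveal nothing more. Let $V_x$ be the span of the functions $\alpha\mapsto\mathcal L(y\mid x,\beta,\alpha)$, $y\in\mathcal Y$. These are the functions of $\alpha$ that have an unbiased estimator from one period with $X_t=x$.

**Assumption 4.** *(i) For each $x$ the functions spanning $V_x$ are linearly independent. (ii) For each $y'\in\mathcal Y$, the intersection $\bigcap_{w\in\mathcal W}V_{(w,y')}$ contains only constants.*

Part (ii) says that the regressor matters. It extends the linear independence condition of Bonhomme, Dano, and Graham (2023). If there were no $\beta$ and (ii) failed at $y'=Y_0$, the mean of some nonconstant function of $\alpha$ would be point identified from the first period.

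In model (1), Assumption 4 holds whenever, for each lagged outcome, the index is not the same function of $\alpha$ for all $w$. Indeed, an affine relation between two choice probabilities extends analytically to all $\alpha\in\mathbb R^p$. Sending the intercept to $\pm\infty$ then shows that the two indices are equal. In the nonparametric example the assumption holds when $\mathcal W$ has at least two points.

**Assumption 5.** *(i) For some $\underline f>0$, $F$ is at least $\underline f$ times Lebesgue measure on an open box $A_0\subset A$. (ii) The true feedback has $\nu$-densities $f_t(w\mid z^{t-1},\alpha)\ge\kappa$ that are analytic in $\alpha$, with $\|f_t(w\mid z^{t-1},\cdot)\|_U\le1/\kappa$ for all $t$, $w$, and $z^{t-1}$.*

This assumption describes the truth and is not imposed on other structures. It implies Assumption 3. It allows the true regressors to be randomly assigned, or to depend smoothly on $\alpha$ and on the past.

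**Theorem 2.** *Suppose that Assumptions 1, 4, and 5 are satisfied. There is $C$ such that the following holds for all $T\ge1$ and $k=\lceil CT\rceil$. If $\beta'\in\mathbb B$ and $F'$ is a distribution on $A$ with*

$$|\beta'-\beta|+d_k(F,F')\le e^{-k},\qquad F'\ge e^{-T}F,$$

*then $(\beta',F')\in\mathcal I_T$. The feedback that reproduces the data can be chosen to have densities $\tilde f_t$ with $|\tilde f_t/f_t-1|\le e^{-T}$.*

The conclusion is exact observational equivalence. Matching $k$ moments makes the two laws of the data very close, because the likelihood is analytic. Assumption 4 then lets the feedback absorb what remains, at a cost of one constant factor per period.

The last statement of the theorem shows how little feedback is needed. Suppose the regressors are in fact randomly assigned, but a relative error of $e^{-T}$ in the assignment probabilities cannot be ruled out. Then the same conclusion holds.

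## 5 The Impact of $T$

Combining the two sections gives the main result.

**Theorem 3.** *Suppose that Assumptions 1–5 are satisfied. There are $c,C>0$ such that for all $T\ge C$:*

*(a) If $(\beta',F')\in\mathcal I_T$, then $|\beta'-\beta|\le e^{-cT}$ and $d_{TV}(F',F'')\le e^{-cT}$ for some $F''\in\mathcal M_{cT}$.*

*(b) If $\beta'\in\mathbb B$, $|\beta'-\beta|\le e^{-CT}$, and $F''\in\mathcal M_{CT}$, then $\big(\beta',(1-e^{-T})F''+e^{-T}F\big)\in\mathcal I_T$.*

The theorem applies to every bounded effect at once. Let $\psi:A\to[0,1]$ be measurable. Let $\omega_k(\psi)$ be the width of the classical moment bounds, that is, the diameter of $\{\int\psi\,dF':F'\in\mathcal M_k\}$. Then

$$(1-e^{-T})\,\omega_{CT}(\psi)\ \le\ \operatorname{diam}\Big\{\int\psi\,dF':F'\in\mathcal F_T\Big\}\ \le\ \omega_{cT}(\psi)+2e^{-cT}.$$

The function $\omega_k$ depends on $\psi$ and $F$ but not on the panel model. The next result gives the rates for the effects of Section 2.

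**Theorem 4.** *Suppose that Assumptions 1–5 are satisfied, $\Delta$ is analytic, and $T\ge C$.*

*(a) If $\Delta(\beta,\cdot)$ is not constant, the identified set for the average effect $\int\Delta\,dF$ has diameter between $e^{-CT}$ and $e^{-cT}$.*

*(b) Suppose that $\Delta(\beta,\alpha)$ has a bounded density under $F$. Let $v=\Delta(\beta,\alpha_0)$, where $\alpha_0\in A_0$ and $\nabla_\alpha\Delta(\beta,\alpha_0)\ne0$, and let $\lambda=\Pr(\Delta\le v)$. Then the identified sets for $\Pr(\Delta\le v)$ and for the $\lambda$-quantile of $\Delta$ have diameter between $c/T$ and $C/T$.*

*(c) The diameter of $\mathcal F_T$ in the distance $d_W$ is between $c/T$ and $C/T$.*

These rates hold at the given data distribution, and not only in a worst case. Part (a) gives an exponential rate of the kind CFHN anticipated, here for bounded effects and recurring regressors. Part (b) shows that this rate is special to smooth averages. The share of individuals with a large effect is far less well identified than the mean effect.

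The distributions behind the lower bounds in (b) and (c) oscillate at scale $1/T$. Faster rates, such as those of Jochmans and Weidner (2024), rest on smoothness restrictions on $F$ that exclude them.

## 6 Estimation

By Theorem 1, the sample mean of $h_\psi$ estimates an analytic average with root mean squared error at most $C(n^{-1/2}+e^{-cT})\|\psi\|_U$. Estimating $F$ is harder, because high moments are noisy. We use polynomials of degree proportional to $\min(T,\log n)$ on a shrinking neighborhood of each individual's preliminary estimate. We then choose the distribution that best fits the resulting averages.

**Theorem 5.** *Suppose that Assumptions 1 and 2 are satisfied and that Assumption 4 holds at some $\beta$. Let $\mathcal S$ be the set of all structures satisfying Assumption 3 for given $\nu$ and $\kappa$. There are $c,C>0$ such that for $C\le T\le n^c$,*

$$c\Big(\frac1T+\frac1{\sqrt{T\log n}}\Big)\le\inf_{\hat F}\sup_{\mathcal S}E\big[d_W(\hat F,F)\big]\le C\Big(\frac1T+\frac1{\sqrt{T\log n}}\Big).$$

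The upper bound uses no smoothness of $F$ or of the feedback. When $T$ is at most of order $\log n$, the estimation error has the same order as the diameter of the identified set. The rate is the one known for binomial mixtures. Continuous regressors, random slopes, and unknown feedback change only the constants.

---

# Supplemental Material

## A1 Introduction

Constants $c$ and $C$ may change from line to line. We use the following facts on a fixed box, for $k\ge1$. The first three are the inequalities of Bernstein and Jackson (DeVore and Lorentz, 1993), applied coordinate by coordinate. The fourth is due to Freud (1955).

**(P1)** A polynomial of degree at most $k$ that is bounded by one on the box is bounded by $C^k$ on any fixed bounded complex set. The absolute values of its coefficients sum to at most $C^k$. The same holds if its $L^1$ or $L^2$ norm on the box is at most one.

**(P2)** A function that is holomorphic and bounded by one on a fixed complex neighborhood of the box is within $C\varrho^k$ of a polynomial of degree at most $k$ on the box, where $\varrho<1$.

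**(P3)** A 1-Lipschitz function is within $C/k$ of a polynomial of degree at most $k$.

**(P4)** On a compact interval, for each $v$ there are polynomials $P^-\le1(\cdot\le v)\le P^+$ of degree at most $k$ with $\int(P^+-P^-)\le C/k$. The constant does not depend on $v$.

We also use a classical oscillating function. Let $\ell$ be the even element of $\{k+2,k+3\}$, and define $\chi_k$ on $[-1,1]$ by $\chi_k(\cos\omega)=\operatorname{sign}\sin(\ell\omega)$ for $\omega\in[0,\pi]$.

**(P5)** The function $\chi_k$ is orthogonal to all polynomials of degree at most $k$, and

$$\Big|\int_0^1\chi_k\Big|=\tan\frac{\pi}{2\ell},\qquad\int_{-1}^1\Big|\int_{-1}^x\chi_k\Big|\,dx\ge\frac1\ell .$$

For orthogonality, note that $P(\cos\omega)\sin\omega$ has frequencies below $\ell$, while $\operatorname{sign}\sin(\ell\omega)$ has only multiples of $\ell$. The equality follows by summing over the intervals between the points $\cos(j\pi/\ell)$. For the inequality, the primitive has slope $\pm1$ on $\ell$ intervals of total length two, and an interval of length $l$ contributes at least $l^2/4$.

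## A2 Supplements to Section 3

### A2.1 Auxiliary result

For a real power series $R(u)=\sum_\gamma R_\gamma u^\gamma$ in $q$ variables, let $\|R\|=\sum_\gamma|R_\gamma|$. This norm is submultiplicative and bounds $|R(u)|$ when $\max_i|u_i|\le1$. Let $\Gamma\subset\Theta$ be a grid of mesh $T^{-1/2}$ with at most $CT^{q/2}$ points.

**Lemma A1.** *Suppose that Assumptions 1 and 2 are satisfied. There are $a,c_1,C>0$, with $a\sqrt{c_1}\le r/2$, such that the following holds for $T\ge C$, each integer $1\le J\le c_1T$, and $\rho=a\sqrt{J/T}$. To each family $P=(P_g)_{g\in\Gamma}$ of power series one can attach a statistic $h_P(Z^T)$ that is linear in $P$. If $\max_g\|P_g\|\le M$, then under every structure satisfying Assumption 3:*

*(i) $E[h_P^2]\le4M^2$.*

*(ii) If $|\psi|\le M$ on $\Theta$, and $|\psi(g+\rho u)-P_g(u)|\le\varepsilon$ whenever $g\in\Gamma$, $|u|\le1$, and $g+\rho u\in\Theta$, then*

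$$|E[h_P]-E[\psi(\theta)]|\le\varepsilon+6M4^{-J}.$$

**Proof.** *Step 1: design points.* There are $x_1,\dots,x_m\in\mathcal X$ such that $\varphi(\theta)=(\mathcal L(y\mid x_l,\theta))_{l,y}$ satisfies

$$|D\varphi(\theta)e|\ge c|e|,\qquad|\varphi(\theta)-\varphi(\theta')|\ge c|\theta-\theta'|\qquad\text{on }\Theta.\tag{A1}$$

The first inequality follows from Assumption 2 and a finite cover of the compact set of pairs $(\theta,e)$ with $|e|=1$. By Taylor's theorem it implies the second when $|\theta-\theta'|$ is small. The remaining pairs $(\theta,\theta')$ form a compact set, and a second finite cover supplies further points $x_l$ that separate them.

Let $\eta\in(0,1)$ be a small constant, fixed below. Write $x_l=(w_l,y_l')$. Let the cell $\mathcal C_l$ be the product of $\{y_l'\}$ and a neighborhood of $w_l$, so small that $\|\mathcal L(y\mid x,\cdot)-\mathcal L(y\mid x_l,\cdot)\|_U\le\eta$ for all $x\in\mathcal C_l$ and all $y$.

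*Step 2: rounds.* In a round we wait for a period with $X_t\in\mathcal C_1$ and record it, then wait for a later period with $X_t\in\mathcal C_2$, and so on through $\mathcal C_m$. The next round then begins.

Given $Z^t$, the event $X_{t+2}\in\mathcal C_l$ has probability at least a positive constant, by Assumption 3 and $\mathcal L>0$. So each successive pair of periods contains a recorded period with conditional probability bounded below. By Azuma's inequality there is $c_0=c_0(\eta)>0$ such that $N=\lfloor c_0T\rfloor$ rounds are complete by period $T$ with probability at least $1-e^{-c_0T}$. Call this event $\Omega$.

For the analysis, continue the process after period $T$ by setting $X_t=x_l$ when $\mathcal C_l$ is awaited and drawing $Y_t$ from $\mathcal L(\cdot\mid X_t,\theta)$. All $N$ rounds are then completed.

Let $S_i$ be the vector of outcome indicators in the $m$ recorded periods of round $i$. Let $\varphi_i(\cdot)$ be the vector of functions $\mathcal L(y\mid X_t,\cdot)$ in those periods. Whether a period is recorded is decided before its outcome is drawn. Hence, at the true $\theta$, the vectors $S_i-\varphi_i(\theta)$ are bounded martingale differences with respect to the filtration generated by $\alpha$ and the history to the end of each round.

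Any average $\bar\varphi$ of the $\varphi_i$ is within $C\eta$ of $\varphi$ on $U$. By Cauchy's estimate, $|D\bar\varphi-D\varphi|\le C\eta$ on $\Theta$. Since $\Theta$ is convex, $\bar\varphi$ satisfies (A1) with $c/2$ when $\eta$ is small.

*Step 3: preliminary estimate.* Let $\bar S$ and $\bar\varphi$ be averages over the first $\lfloor N/2\rfloor$ rounds, and let $\hat\theta$ minimize $|\bar S-\bar\varphi(g)|$ over $g\in\Gamma$. Then

$$|\hat\theta-\theta|\le C|\bar S-\bar\varphi(\theta)|+CT^{-1/2}.$$

Azuma's inequality gives $\|\hat\theta-\theta\|_{L^{2J}}\le C\sqrt{J/T}$. With $u_0=(\theta-\hat\theta)/\rho$, this is

$$\|u_0\|_{L^{2J}}\le C/a.\tag{A2}$$

*Step 4: the recursion.* Divide the remaining rounds into $J$ consecutive blocks of $B=\lfloor N/(2J)\rfloor$ rounds, discarding any left over. For small $c_1$ we have $B\ge c_0T/(8J)$. Let $\bar S_j$ and $\bar\varphi_j$ be the averages in block $j$. Let $G$ be the least squares left inverse of $D\varphi(\hat\theta)$, which is bounded by (A1). Define the vector of power series

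$$\xi_j(u)=u+\rho^{-1}G\{\bar S_j-\bar\varphi_j(\hat\theta+\rho u)\},\qquad\lambda_j=\max_{i\le q}\|\xi_{ji}\|.$$

Write $E_{j-1}$ for expectation given $\alpha$ and the history before block $j$. On $\Omega_0=\{|u_0|\le1\}$ the series converges at $u_0$, and

$$E_{j-1}[\xi_j(u_0)]=u_0.\tag{A3}$$

The constant term of $\xi_j$ has norm at most $C|u_0|+C\rho^{-1}|\bar S_j-\bar\varphi_j(\theta)|$. The linear term is $(I-GD\bar\varphi_j(\hat\theta))u$ and has norm at most $C\eta$. The higher terms have norm at most $C\rho$, by Cauchy's estimate and $\rho\le r/2$. Therefore

$$(E_{j-1}[\lambda_j^2])^{1/2}\le C_1\big(\eta+\rho+(\rho^2B)^{-1/2}+|u_0|\big),$$

where $C_1\ge1$ does not depend on $\eta$, $a$, or $c_1$. Also $\rho^2B\ge a^2c_0/8$.

Choose first $\eta$ small, then $a$ large, and then $c_1$ small. By (A2) we can arrange that

$$(E_{j-1}[\lambda_j^2])^{1/2}\le\tfrac18+C_1|u_0|,\qquad C_1\|u_0\|_{L^{2J}}\le\tfrac18,\qquad e^{-c_0T/2}\le4^{-J}.$$

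The variable $u_0$ is determined by $\alpha$ and the history before the first block. Iterated expectations thus give

$$\|\lambda_1\cdots\lambda_j\|_{L^2}\le4^{-j}\quad(j\le J),\qquad\Pr(\Omega_0^c)\le8^{-2J}.\tag{A4}$$

For a power series $R$, assign each nonconstant monomial to the first variable it contains. This defines linear maps $Q_i$ with

$$R(u)=R(0)+\sum_iu_iQ_i[R](u),\qquad\sum_i\|Q_i[R]\|=\|R-R(0)\|.$$

Set $R_0=P_{\hat\theta}$ and

$$R_j=R_{j-1}(0)+\sum_i\xi_{ji}\,Q_i[R_{j-1}],\qquad h_P=R_J(0)\,1(\Omega).$$

The statistic $h_P$ is a function of the observed data and is linear in $P$.

*Step 5: the bounds.* We have $\|R_j-R_{j-1}(0)\|\le\lambda_j\|R_{j-1}-R_{j-1}(0)\|$. By induction, both $\|R_j-R_j(0)\|$ and $|R_j(0)-R_{j-1}(0)|$ are at most $M\lambda_1\cdots\lambda_j$. By (A4), $\|R_J(0)\|_{L^2}\le M\sum_{j\ge0}4^{-j}\le2M$. This proves (i).

On $\Omega_0$, equation (A3) makes $R_j(u_0)$ a martingale, and $|R_J(u_0)-R_J(0)|\le M\lambda_1\cdots\lambda_J$. Hence

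$$\big|E[1(\Omega_0)\{R_J(0)-P_{\hat\theta}(u_0)\}]\big|\le M4^{-J}.$$

By the Cauchy–Schwarz inequality, the events $\Omega^c$ and $\Omega_0^c$ each contribute at most $2M4^{-J}$ to $E|R_J(0)|$. Finally, $|P_{\hat\theta}(u_0)-\psi(\theta)|\le\varepsilon$ on $\Omega_0$, and $E[|\psi(\theta)|1(\Omega_0^c)]\le M4^{-J}$. Adding these bounds gives (ii). Q.E.D.

### A2.2 Proof of Theorem 1

Apply Lemma A1 with $J=\lfloor c_1T\rfloor$, taking $P_g$ to be the Taylor series of $u\mapsto\psi(g+\rho u)$. Since $\rho\le r/2$, Cauchy's estimate gives $\|P_g\|\le2^q\|\psi\|_U$. Take this value for $M$, and $\varepsilon=0$. Q.E.D.

## A3 Supplements to Section 4

### A3.1 Auxiliary result

The following lemma shows that one period of feedback can produce any small change in that period's data that preserves total probability.

**Lemma A2.** *Suppose that Assumptions 1 and 4 are satisfied. There is $C$ such that the following holds for all $\beta'\in\mathbb B$ near $\beta$ and all $y'\in\mathcal Y$. If $\tau(w,y)$ is bounded and measurable with $\int\sum_y\tau(w,y)\,d\nu(w)=0$, there is $\zeta(\alpha,w)$ on $A_0\times\mathcal W$, linear in $\tau$, with $\sup|\zeta|\le C\sup|\tau|$ and*

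$$\int\zeta(\alpha,w)\,d\nu(w)=0,\qquad\int_{A_0}\zeta(\alpha,w)\,\mathcal L(y\mid w,y',\beta',\alpha)\,d\alpha=\tau(w,y).$$

**Proof.** Work in $L^2(A_0)$. By analyticity, Assumption 4 continues to hold for functions restricted to $A_0$. Let $\Pi_w$ be the orthogonal projection on the span of the functions $\mathcal L(y\mid w,y',\beta',\cdot)$.

By Assumption 4(i) and compactness, the Gram matrices of these functions are uniformly invertible for $\beta'$ near $\beta$. So $\Pi_w$ is norm continuous in $(w,\beta')$, and $\sup|\Pi_wu|\le C\|u\|_{L^2}$.

The operator $\bar\Pi=\int\Pi_w\,d\nu(w)$ is compact, self-adjoint, and nonnegative. It fixes constants, because choice probabilities sum to one. It therefore maps the space $L^2_0$ of functions with zero integral into itself.

At $\beta'=\beta$ its norm on $L_0^2$ is less than one. Otherwise there would be a nonzero $u\in L_0^2$ with $\bar\Pi u=u$. Then $\Pi_wu=u$ for $\nu$-almost every $w$, and by continuity for every $w\in\mathcal W$. This contradicts Assumption 4(ii). By continuity, $I-\bar\Pi$ has a uniformly bounded inverse on $L_0^2$ for $\beta'$ near $\beta$.

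Let $v_w$ be the element of the range of $\Pi_w$ whose inner product with $\mathcal L(y\mid w,y',\beta',\cdot)$ is $\tau(w,y)$ for each $y$. Then $\sup|v_w|\le C\sup|\tau|$ and $\int v_w\,d\alpha=\sum_y\tau(w,y)$. Hence $\bar v=\int v_w\,d\nu$ lies in $L_0^2$. Put

$$u=-(I-\bar\Pi)^{-1}\bar v,\qquad\zeta(\cdot,w)=v_w+(I-\Pi_w)u.$$

Both required equations hold. The uniform bound follows from $u=\bar\Pi u-\bar v$. Q.E.D.

### A3.2 Proof of Theorem 2

*Step 1: the laws of the data are close.* Define

$$\Lambda_t(z^t;\beta,\alpha)=\prod_{s\le t}f_s(w_s\mid z^{s-1},\alpha)\,\mathcal L(y_s\mid x_s,\beta,\alpha),\qquad\Lambda_0=1,$$

$$e_t(z^t)=\int\Lambda_t(z^t;\beta,\alpha)\,dF-\int\Lambda_t(z^t;\beta',\alpha)\,dF'.$$

Thus $e_t$ is the difference between the densities of $Z^t$ under the true structure and under $(\beta',F',f)$. It satisfies $e_0=0$ and $\int\sum_{y_t}e_t\,d\nu(w_t)=e_{t-1}$.

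Each $\Lambda_t$ is analytic in $\theta$ with $\|\Lambda_t\|_U\le C^T$. Cauchy's estimate in $\beta$ and (P2) in $\alpha$ give

$$\varepsilon:=\max_{t\le T}\sup|e_t|\le C^T\big(|\beta'-\beta|+d_k(F,F')+\varrho^k\big)\le C^T(e^{-k}+\varrho^k).\tag{A5}$$

The constants here and in Step 2 do not depend on $k$. We take $k/T$ large enough that Lemma A2 applies to $\beta'$.

*Step 2: an exact correction.* We construct functions $D_t(\alpha,z^t)$, for $\alpha\in A_0$, with $D_0=0$ and

$$\int_{A_0}D_t\,d\alpha=e_t.\tag{A6}$$

Suppose that $D_{t-1}$ satisfies (A6). For fixed $z^{t-1}$ let

$$\tau(w,y)=e_t(z^{t-1},w,y)-\int_{A_0}D_{t-1}\,\mathcal L(y\mid w,y_{t-1},\beta',\alpha)\,d\alpha.$$

Then $\int\sum_y\tau\,d\nu=e_{t-1}-e_{t-1}=0$. Take $\zeta$ from Lemma A2, which is measurable in $z^{t-1}$ by its construction, and set

$$\tilde D_t=D_{t-1}+\zeta(\alpha,w_t),\qquad D_t=\tilde D_t\,\mathcal L(y_t\mid x_t,\beta',\alpha).$$

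Then (A6) holds at $t$, and $\int\tilde D_t\,d\nu(w_t)=D_{t-1}$. Also,

$$\sup|D_t|\le\sup|\tilde D_t|\le C(\sup|D_{t-1}|+\varepsilon).$$

Hence all of the $D_t$ and $\tilde D_t$ are bounded by $C^T\varepsilon$.

*Step 3: the new feedback.* Let $f'$ be the density of the absolutely continuous part of $F'$. We may take $f'\ge e^{-T}\underline f$ on $A_0$. So $\mu_t=f'(\alpha)\Lambda_t(z^t;\beta',\alpha)$ is at least $c^T$ on $A_0$, for all $t\le T$. By (A5), if $k/T$ exceeds a large enough constant, then

$$|D_{t-1}|,\ |\tilde D_t|\le\tfrac14e^{-T}\kappa\,\mu_{t-1}.\tag{A7}$$

For $\alpha\in A_0$, outside a Lebesgue null set carrying the singular part of $F'$, define

$$\tilde f_t=\frac{\mu_{t-1}f_t+\tilde D_t}{\mu_{t-1}+D_{t-1}}.$$

For all other $\alpha$ let $\tilde f_t=f_t$. Then $\int\tilde f_t\,d\nu=1$. Inequality (A7) and $f_t\ge\kappa$ give $|\tilde f_t/f_t-1|\le e^{-T}$. So $(\beta',F',\tilde f)$ is a structure.

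By induction on $t$, its law for $(\alpha,Z^t)$ equals the law under $(\beta',F',f)$ plus the signed measure with density $D_t$. By (A6) at $t=T$, its law for $Z^T$ is the true one. Q.E.D.

## A4 Supplements to Section 5

### A4.1 Proof of Theorem 3

For (a), apply (2) to the coordinates of $\beta$ to bound $|\beta'-\beta|$. By (2) and (P1),

$$d_k(F,F')\le C^ke^{-cT}\qquad(k\ge1).\tag{A8}$$

Let $(p_\gamma)$ be an orthonormal basis in $L^2(A_0)$ for the polynomials of degree at most $k$. Define

$$D=1(\alpha\in A_0)\sum_\gamma p_\gamma\int p_\gamma\,d(F-F').$$

The signed measure $F'+D\,d\alpha$ has the same moments as $F$ through order $k$. By (P1) and (A8), $\sup|D|\le C^ke^{-cT}$.

Take $k=\lfloor c'T\rfloor$ with $c'$ small. Then $\delta=\sup|D|/\underline f$ is at most $Ce^{-cT/2}$, which is less than one for large $T$. Put

$$F''=(1-\delta)(F'+D\,d\alpha)+\delta F.$$

This measure is nonnegative by Assumption 5(i). It belongs to $\mathcal M_k$, and $d_{TV}(F',F'')\le C\delta$. Reducing $c$ gives (a).

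For (b), the mixture $F'=(1-e^{-T})F''+e^{-T}F$ satisfies $F'\ge e^{-T}F$, and $d_k(F,F')=0$ for $k\le CT$. For $C$ large enough, Theorem 2 applies. Q.E.D.

### A4.2 Proof of Theorem 4

For the lower bounds let $k=\lceil CT\rceil$ be as in Theorem 2. We use distributions $F'=F+D\,d\alpha$, where $D$ vanishes outside $A_0$, integrates to zero, and has $|D|\le\underline f/2$. These satisfy $F/2\le F'\le3F/2$. So $(\beta,F')\in\mathcal I_T$ whenever $d_k(F,F')\le e^{-k}$.

*(a)* The upper bound is (2). For the lower bound, $\Delta(\beta,\cdot)$ is not constant on $A_0$, by analyticity. Let $\bar\Delta$ be its Lebesgue average on $A_0$, and take $D=ce^{-k}(\Delta-\bar\Delta)$ there. For small $c$ we have $d_k(F,F')\le\int|D|\le e^{-k}$. The average effect changes by a fixed positive multiple of $e^{-k}$.

*(b)* Apply (P4) with degree $j$ and any threshold $v'$, on an interval containing $\Delta(\Theta)$. By (P1), the functions $P^\pm\circ\Delta$ are analytic with norm at most $C^j$. For $(\beta',F')\in\mathcal I_T$, inequality (2) and the bounded density of $\Delta$ give

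$$F'\{\Delta(\beta',\cdot)\le v'\}\le\int P^+(\Delta(\beta,\alpha))\,dF+C^je^{-cT}\le F\{\Delta(\beta,\cdot)\le v'\}+C/j+C^je^{-cT}.$$

The reverse inequality follows in the same way from $P^-$. Take $j$ to be a small multiple of $T$. The two distribution functions of $\Delta$ then differ by at most $C/T$, uniformly in $v'$.

Since $\alpha_0\in A_0$ and the gradient there is nonzero, the true distribution function increases by at least $cs$ on each of $[v-s,v]$ and $[v,v+s]$, for small $s$. So the true $\lambda$-quantile is $v$, and the $\lambda$-quantile under $(\beta',F')$ is within $C/T$ of it.

For the lower bound, suppose without loss of generality that $\partial\Delta/\partial\alpha_1\ne0$ at $\alpha_0$. The implicit function theorem gives $s>0$, a small box $A'$ for the other coordinates $\alpha_{-1}$, and a function $a(\alpha_{-1})$ with the following property. The tube

$$\{\alpha:\ \alpha_{-1}\in A',\ |\alpha_1-a(\alpha_{-1})|\le s\}$$

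lies in $A_0$, and within it $\Delta\le v$ holds exactly on one side of $\alpha_1=a(\alpha_{-1})$. On the tube let

$$D=\pm\tfrac12\underline f\,\chi_k\big((\alpha_1-a(\alpha_{-1}))/s\big),$$

and let $D=0$ elsewhere. Integrating first over $\alpha_1$ and using (P5) shows that $d_k(F,F')=0$. It also shows that, for one choice of sign, $F'\{\Delta\le v\}\ge\lambda+c/k$. The density of $\Delta$ under $F'\le3F/2$ is bounded, so the $\lambda$-quantile under $F'$ is at most $v-c/k$.

*(c)* By (P3) and (A8), $d_W(F,F')\le C/j+C^je^{-cT}$ for $F'\in\mathcal F_T$. Taking $j$ to be a small multiple of $T$ gives the upper bound.

For the lower bound, use the last $D$ on any tube in $A_0$ with $a(\cdot)$ constant. The distance $d_W(F,F')$ is at least the $L^1$ distance between the distribution functions of $\alpha_1$. By (P5) this is at least $c/k$. Q.E.D.

## A5 Supplements to Section 6

### A5.1 Proof of the upper bound in Theorem 5

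Let $K=\lfloor c_2\min(T,\log n)\rfloor$ for a small constant $c_2$. The condition $C\le T\le n^c$ ensures that $K\ge1$. Let $J=a_1K$ for a large integer $a_1$, and let $\rho=a\sqrt{J/T}$.

Let $\Psi$ be a countable, uniformly dense set of the 1-Lipschitz functions on $A$ that vanish at a fixed point. Extend each of them to a 1-Lipschitz function on $\mathbb R^p$, and regard it as a function of $\theta$.

For $\psi\in\Psi$ and $g\in\Gamma$, (P3) gives a polynomial $P_g$ of degree at most $K$ that is within $C\rho/K$ of $\psi(g+\rho u)$ on $[-1,1]^q$. By (P1), $\|P_g\|$ and $\sup_\Theta|\psi|$ are at most $C_2^K$, for a constant $C_2$ that does not depend on $a_1$. Choose $a_1$ so that $C_24^{-a_1}\le e^{-1}$, and then $c_2$ small enough that $J\le c_1T$.

Let $h_\psi$ be the statistic from Lemma A1. Then

$$\sup_{\psi\in\Psi}\Big|E[h_\psi]-\int\psi\,dF\Big|\le\frac{C}{\sqrt{TK}}+6e^{-K}.$$

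By linearity, $h_\psi=\sum_{g\in\Gamma}\sum_{|\gamma|\le K}P_{g,\gamma}h_{g,\gamma}$. The statistics $h_{g,\gamma}$ do not depend on $\psi$, and $E[h_{g,\gamma}^2]\le4$ by Lemma A1(i). Writing $\bar h_\psi$ for the sample mean over individuals, we obtain

$$E\sup_{\psi\in\Psi}|\bar h_\psi-E[h_\psi]|\le2C_2^K(K+1)^q\,|\Gamma|\,n^{-1/2}\le Cn^{-1/4},$$

when $c_2$ and the exponent $c$ in $T\le n^c$ are small. If $c$ is also at most $\min(c_2,1/4)$, then $e^{-K}$ and $n^{-1/4}$ are both at most $C/\sqrt{TK}$.

Let $\hat F$ minimize $\sup_{\psi\in\Psi}|\int\psi\,d\hat F-\bar h_\psi|$ over a finite $1/n$-net, in $d_W$, of the distributions on $A$. Then

$$d_W(\hat F,F)\le2\sup_{\psi\in\Psi}\Big|\bar h_\psi-\int\psi\,dF\Big|+\frac1n.$$

Hence $E[d_W(\hat F,F)]\le C/\sqrt{TK}$, which is the stated rate. Q.E.D.

### A5.2 Proof of the lower bound in Theorem 5

Fix a $\beta$ at which Assumption 4 holds. Let each $W_t$ be drawn from $\nu$, independently of $\alpha$ and the past. Let $F$ be uniform on $A$. Assumption 5 then holds. Put $K=\lceil\log(8n)\rceil$.

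By Theorem 4(c), two structures with the same law of the data have effect distributions at distance at least $c/T$. Both belong to $\mathcal S$, because Assumption 3 depends only on that law. So the minimax risk is at least $c/T$. This proves the bound when $T\le K/r^2$.

Now let $T>K/r^2$ and $R=\sqrt{K/T}<r$. Write $\Lambda(\alpha)$ for the likelihood of $Z^T$, and $\|\cdot\|_1$ for its $L^1$ norm over data values. Let $\mathbf e_1$ be the first coordinate vector.

For $\alpha\in A$ and complex $z$ with $|z|\le r$, the choice probabilities at $\alpha+z\mathbf e_1$ still sum to one. They differ from those at $\alpha$ by at most $C|z|$. Hence

$$\Big(\sum_y|\mathcal L(y\mid x,\beta,\alpha+z\mathbf e_1)|\Big)^2\le\sum_y\frac{|\mathcal L(y\mid x,\beta,\alpha+z\mathbf e_1)|^2}{\mathcal L(y\mid x,\beta,\alpha)}\le1+C|z|^2.$$

Integrating out the periods from last to first gives $\|\Lambda(\alpha+z\mathbf e_1)\|_1\le e^{CK}$ for $|z|=R$. By Cauchy's formula, the $j$th Taylor coefficient in $z$ has $L^1$ norm at most $e^{CK}R^{-j}$.

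Divide the range of $\alpha_1$ into equal intervals of half-length $s\in[R/(2a_2),R/a_2]$, where $a_2$ is a large constant. On the interval with center $b$, let $F^\pm$ have density $1\pm\chi_K((\alpha_1-b)/s)$ relative to $F$. With the same regressor process, both structures belong to $\mathcal S$.

Expand $\Lambda$ about the center of each interval. By (P5), the terms of order at most $K$ cancel. So the total variation distance between the two laws of $Z^T$ is at most

$$e^{CK}\sum_{j>K}a_2^{-j}\le e^{-K}$$

for large $a_2$. The distance between the laws of the whole sample is then at most $ne^{-K}\le1/8$.

On the other hand, (P5) gives $d_W(F^+,F^-)\ge cs/K\ge c/\sqrt{TK}$. Le Cam's two-point inequality shows that the minimax risk is at least $c/\sqrt{T\log n}$. Together with the bound $c/T$, this completes the proof. Q.E.D.
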